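\documentclass[10pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{cite}

\newcommand{\ket}[1]{\vert#1\rangle}
\newcommand{\bra}[1]{\langle#1\vert}
\newcommand{\braket}[2]{\langle#1\vert#2\rangle}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\id}{\mathbb{I}}

\begin{document}

\title{Arbitrarily efficient Bell state analyzer for time-bin qubits with laser light and a fixed number of auxiliary photons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that one fixed state of 50 auxiliary photons, together with laser light, passive linear optics, ideal photon counting and feed-forward, allows an error-free Bell state measurement for time-bin qubits with efficiency arbitrarily close to 100\%. Previous linear-optical analyzers approach this limit only as their nonclassical resources grow without bound. Here, only the amount of laser light and the number of feed-forward steps increase.
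\end{abstract}

\section{Introduction}

Teleportation, entanglement swapping and photonic quantum computation all rely on the Bell state measurement (BSM), which identifies the two-qubit states
\[
\ket{\phi^\pm}=\frac{1}{\sqrt2}(\ket{00}\pm\ket{11})
\qquad\mbox{and}\qquad
\ket{\psi^\pm}=\frac{1}{\sqrt2}(\ket{01}\pm\ket{10}).
\]
For a time-bin qubit, $\ket0$ and $\ket1$ describe one photon in an early and a late temporal mode, respectively. An analyzer is error-free if it either names the correct Bell state or reports a failure. Its efficiency $\eta_{BSM}$ is the probability of naming a state, averaged over the four inputs. A passive interferometer without auxiliary light is limited to 50\% \cite{Calsamiglia01}. With detectors of efficiency $\eta_{det}$, the usual beam splitter analyzer gives
\begin{equation}
\eta_{BSM}=\tfrac12\eta_{det}^2 .
\label{eq:standard}
\end{equation}
Valivarthi \textit{et al.} reached this value for time-bin qubits by using detectors that recover between the two bins, and reported $\eta_{BSM}=29.3\%$ \cite{Valivarthi14}. Better detectors cannot remove the factor $1/2$.

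Additional nonclassical resources can (see \cite{Bianchi25} for a review). Four unentangled photons allow an efficiency of $3/4$ \cite{Ewert14}, and 28 allow $403/512$ \cite{Yamazaki23}. Squeezing before detection gives 64.3\% at one particular setting \cite{Zaidi13}, and up to 59.6\% without such fine tuning \cite{Kilmer19}. Experiments with auxiliary photons have reported 57.9\% \cite{Bayerbach23} and 69.3\% \cite{Hauser24}, and have recently been extended to entanglement swapping \cite{Bayerbach26}. Other approaches require hyperentangled or encoded inputs \cite{Kwiat98,Reiss26}, and do not apply to two arbitrary time-bin qubits.

However, approaching unit efficiency is costly. The analyzer of Grice uses $N=2^j-2$ entangled photons and fails with probability $1/(N+2)$ \cite{Grice11}. The teleportation of Knill, Laflamme and Milburn (KLM) also fails with probability of order $1/N$ \cite{KLM01}, and a variant replaces these failures by errors of order $1/N^2$ \cite{Franson02}. To our knowledge, every published linear-optical scheme whose efficiency tends to one needs an ever larger nonclassical resource. Yet the no-go theorem of \cite{Lutkenhaus99} only excludes a failure probability of exactly zero. Furthermore, Takeoka, Sasaki and L\"utkenhaus showed that laser light and adaptive photon counting suffice to distinguish any \textit{two} orthogonal states, and asked whether this approach extends to more states \cite{Takeoka06}.

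In this paper we show that the nonclassical resource can be kept fixed. We assume lossless passive optics with switches and delay lines, perfect mode matching, ideal photon-number-resolving detectors, feed-forward, and coherent states of finite amplitude. Our result is the following.

\medskip\noindent
\textit{There is a state of 50 auxiliary photons such that, for every $0<\epsilon<1/2$, one copy of it allows an error-free BSM with}
\begin{equation}
\eta_{BSM}\ge 1-\epsilon ,
\label{eq:main}
\end{equation}
\textit{using $O(\epsilon^{-6}\log^4(1/\epsilon))$ feed-forward steps. More generally, a fixed state of $24m+2$ photons allows any measurement on $m$ time-bin qubits to be performed exactly, apart from a heralded failure whose probability is at most $\epsilon$ and does not depend on the input.}
\medskip

The idea is as follows. KLM teleportation counts the photons in one mode of the qubit together with those of an auxiliary state, and fails when the count reveals the qubit value. Suppose that the auxiliary photon number distribution is shifted beforehand by one unit, depending on the qubit value, so as to compensate. Then no count reveals anything. The shifted and unshifted states can be almost parallel, so that a weak, partial copy of the qubit value is enough to control the shift. We show that laser light allows making such a copy, of fixed strength, with arbitrarily small failure probability.

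Section \ref{sec:det} introduces the adaptive detector on which the scheme relies, and section \ref{sec:setup} describes the analyzer. Its error rate and efficiency are derived in section \ref{sec:results}, and section \ref{sec:conclusions} discusses consequences and open questions.

\section{Adaptive photon counting with laser light}\label{sec:det}

Let $V$ be the space of states of one mode with at most two photons. The mode may be entangled with other systems. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_1$ for the trace norm. The detector has the following property.

\medskip\noindent
\textit{Let $X$ be a traceless operator on $V$, not necessarily Hermitian, and let $0<\xi<1/2$. Using coherent states, beam splitters and $O(\xi^{-6}\log^4(1/\xi))$ adaptive photon counts, one can measure the mode such that each outcome acts on $V$ as an unnormalized bra $\bra e$, with}
\begin{equation}
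\sum_e\ket e\bra e=\id
\qquad\mbox{and}\qquad
\sum_e\big|\bra eX\ket e\big|\le\xi\|X\| .
\label{eq:det}
\end{equation}

\noindent
We call this a detector \textit{tuned to} $X$. It imposes two real constraints on almost all outcomes, one each from the Hermitian and anti-Hermitian parts of $X$. That two constraints can be met by some measurement was observed by Walgate \textit{et al.} \cite{Walgate00}. The optical construction is that of Dolinar \cite{Dolinar73} and of Takeoka \textit{et al.} \cite{Takeoka06}, who used it to keep two states orthogonal. As we need a bound that is uniform in $X$, we derive Eq.~(\ref{eq:det}) in full.

Normalize $\|X\|=1$, take $\Lambda\ge12$, and set
\[
\delta=\Lambda^{-6},\qquad \kappa=\delta\Lambda^2=\Lambda^{-4},\qquad T=\lceil 2\Lambda^6\ln\Lambda\rceil .
\]
The mode passes $T$ beam splitters of reflectivity $\delta$. A coherent state $\ket\alpha$ enters the free port of each, and the photons in the reflected output are counted. At the end, the transmitted mode is counted as well.

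The coherent states only displace the outputs by known amounts. If the mode arrives with displacement $\gamma$, the choice $\alpha=\sqrt{\delta/(1-\delta)}\,(\beta-\gamma)$ displaces the counted output by $\sqrt\delta\beta$, for any desired $\beta$. The transmitted mode then carries the displacement $(\gamma-\delta\beta)/\sqrt{1-\delta}$. We describe it in the frame in which this displacement is removed. A count $j$ then acts as an operator $M_j$ on $V$, and the sum over $j$ is a loss channel of transmission $1-\delta$, whatever the value of $\beta$. With $G_j=M_j^\dagger M_j$ and $L=\hat a+\beta$, where $\hat a$ is the annihilation operator, the factorial moments of the count are
\begin{equation}
\sum_j jG_j=\delta L^\dagger L,\qquad \sum_j j(j-1)G_j=\delta^2L^{\dagger2}L^2 .
\label{eq:moments}
\end{equation}
We always take $|\beta|\le B=\Lambda-\sqrt2$. Since $\|\hat a\|=\sqrt2$ on $V$, this gives $\|L\|\le\Lambda$. If $|\beta|=B$, we also have $L^\dagger L\ge(\Lambda-2\sqrt2)^2\ge\Lambda^2/2$.

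To choose $\beta$, let $K$ be the product of the operators $M_j$ for the counts recorded so far. We assign this record the probability $\Tr(KK^\dagger)/3$, as for the input $\id/3$, and denote the corresponding average by $\mathbb E$. Records of probability zero are omitted. Define
\[
Y=\frac{\Tr(KXK^\dagger)}{\Tr(KK^\dagger)},\qquad
\rho=\frac{KK^\dagger}{\Tr(KK^\dagger)},\qquad
Z=\frac{K(X-Y)K^\dagger}{\Tr(KK^\dagger)} .
\]
Initially $Y=0$, and always $|Y|\le1$ and $\Tr Z=0$. The next count $j$ has probability $p_j=\Tr(\rho G_j)$ and changes $Y$ by $z_j/p_j$, where $z_j=\Tr(ZG_j)$. We have $|z_j|\le2p_j$ and $\sum_jz_j=0$. The change of $Y$ therefore has zero mean, and its variance is $D=\sum_j|z_j|^2/p_j$.

Equation (\ref{eq:moments}) gives $p_0\ge1-\kappa$, $\sum_{j\ge2}jp_j\le\kappa^2$, and $\sum_jjz_j=\delta\,\tau(\beta)$, where
\[
\tau(\beta)=\nu+\beta^*\,\Tr(Z\hat a)+\beta\,\Tr(Z\hat a^\dagger),\qquad
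\nu=\Tr(Z\hat a^\dagger\hat a),\qquad |\nu|\le4 .
\]
It follows that
\begin{equation}
\sum_{j\ge2}|z_j|\le\kappa^2,\qquad |z_1|\le\delta|\tau|+2\kappa^2,\qquad |z_0|\le\delta|\tau|+3\kappa^2 .
\label{eq:z}
\end{equation}
There are two cases. If $\tau$ has a zero with $|\beta|\le B$, we choose it, and obtain $D\le2\sum_j|z_j|\le12\kappa^2$.

Otherwise, we choose $\beta$ with $|\beta|=B$ and $|\tau(\beta)|\le|\nu|$. This is possible because $\tau(\beta)-\nu$ is a real-linear map of the complex plane. If this map is singular, we take $\beta$ in its kernel. If it is invertible, we scale the unique zero of $\tau$ down to modulus $B$. Equation (\ref{eq:z}) now gives $|z_0|,|z_1|\le5\delta$. Moreover, $p_1\ge\kappa/2-\kappa^2\ge\kappa/4$ and $p_0\ge\kappa/4$, so that $D\le200\delta^2/\kappa+2\kappa^2$.

In both cases $D\le202\Lambda^{-8}$. The variances of the $T\le3\Lambda^6\ln\Lambda$ steps add, because each change has zero conditional mean. After the last beam splitter we thus have
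\begin{equation}
\mathbb E|Y|\le\sqrt{\mathbb E|Y|^2}\le25\sqrt{\ln\Lambda}/\Lambda .
\label{eq:Y}
\end{equation}

It remains to treat the final count. Let $Q=\id-\ket0\bra0$ and $q=\Tr(\rho Q)$. The input $\id/3$ has mean photon number one, so $\mathbb E q\le(1-\delta)^T\le\Lambda^{-2}$. The block $QZQ$ has trace norm at most $2q$, and so has the vacuum block, since $\Tr Z=0$. By the Cauchy--Schwarz inequality, each off-diagonal block has trace norm at most $2\sqrt q$. Hence $\|Z\|_1\le8\sqrt q$ and $\mathbb E\|Z\|_1\le8/\Lambda$. The final count is a measurement in an orthonormal basis, so every complete record acts as a bra, and
\[
\sum_e\big|\bra eX\ket e\big|\le3\,\mathbb E\big(|Y|+\|Z\|_1\big)\le100\sqrt{\ln\Lambda}/\Lambda .
\]
A suitable $\Lambda=O(\xi^{-1}\sqrt{\log(1/\xi)})$ gives Eq.~(\ref{eq:det}) and the stated number of steps. The laser energy is also polynomial: $|\gamma|\le T\delta\Lambda(1-\delta)^{-T/2}=O(\Lambda^2\ln\Lambda)$, and hence $\sum|\alpha|^2=O(\Lambda^4\ln^3\Lambda)$.

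As a first application, consider a mode with occupation 0 or 1, and suppose that this occupation is also recorded in the position of another photon. We measure the mode with a detector tuned to $\ket0\bra0-\ket1\bra1$. The two branches of the state acquire the known factors $e_k=\braket ek$, $k=0,1$. Phase shifters and attenuators acting on the other photon turn both factors into $\min(|e_0|,|e_1|)$, and a click in the reject port of an attenuator signals failure. The mode is thereby removed without changing the superposition. For every input, this succeeds with probability
\begin{equation}
\sum_e\min(|e_0|^2,|e_1|^2)=1-\frac12\sum_e\big||e_0|^2-|e_1|^2\big|\ge1-\xi/2 .
\label{eq:erase}
\end{equation}
We refer to this as \textit{erasing} the mode. Ralph, Lund and Wiseman achieved the same by an adaptive phase measurement \cite{Ralph05}.

\section{Setup of the analyzer}\label{sec:setup}

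Throughout, we set
\[
n=23,\qquad s=\cos\frac{\pi}{n+1}=\cos\frac{\pi}{24} .
\]
Switches and delay lines map all time bins onto separate, simultaneous modes.

Each input qubit is assigned a \textit{probe} and a \textit{ring}. The probe is one time-bin qubit $\ket l_S$, $l\in\{0,1\}$. The ring consists of $n$ photons in $2n$ modes, which are numbered $1,\dots,2n$ modulo $2n$. For $h\in\mathbb Z_{2n}$, the ring state $\ket h_R$ has one photon in each of the modes $h-n+1,\dots,h$.

Two further photons are shared among all inputs. The \textit{control photon} $C$ has one mode for each joint value of all labels $l$ and $h$. The \textit{final photon} $F$ has one mode for each joint value of the labels $h$. For two inputs, A and B, the auxiliary state is
\begin{equation}
\frac1{4n}\sum_{l_A,l_B}\ \sum_{h_A,h_B}
\ket{l_A,h_A,l_B,h_B}_C\,\ket{h_A,h_B}_F\,
\ket{l_A}_{S_A}\ket{h_A}_{R_A}\,\ket{l_B}_{S_B}\ket{h_B}_{R_B} .
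\label{eq:aux}
\end{equation}
It contains $2(n+1)+2=50$ photons. The analogous state for $m$ inputs contains $24m+2$.

An interferometer can apply any unitary to the modes of a single photon \cite{Reck94}. With additional ports it can apply any linear map of norm at most one, failure being signalled by a click in such a port. We may therefore treat the labels of $C$ as separate registers on which all operations are available, and similarly for $F$. In terms of these registers, Eq.~(\ref{eq:aux}) is a product over the inputs, and we describe the processing of one of them. Its state is $\sum_x c_x\ket x$, with $x$ photons in the late mode $a$ and $1-x$ photons in the early mode $b$. The $c_x$ may be vectors in the state space of other systems.

\paragraph{Step 1: preparing the probe.}
We erase the early mode of the probe, using the label $l$ of $C$. Its late mode $d$ is left in the state $(\ket0_d\ket0_l+\ket1_d\ket1_l)/\sqrt2$.

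\paragraph{Step 2: making a partial copy.}
Modes $a$ and $d$ meet on a 50/50 beam splitter, $\hat a^\dagger\to(\hat u^\dagger+\hat v^\dagger)/\sqrt2$ and $\hat d^\dagger\to(\hat u^\dagger-\hat v^\dagger)/\sqrt2$. Output $u$ is measured with a detector tuned to $\mathrm{diag}(1,\omega,\omega^2)$ in the photon number basis, where $\omega=e^{2\pi i/3}$. An outcome $\bra f$, with $f_k=\braket fk$, leaves the unnormalized state $\sum_xc_x\ket{1-x}_b\ket{\Psi_x}$, where
\begin{equation}
\begin{split}
\ket{\Psi_0}&=\tfrac1{\sqrt2}f_0\ket0_v\ket0_l+\tfrac12\big(f_1\ket0_v-f_0\ket1_v\big)\ket1_l ,\\
\ket{\Psi_1}&=\tfrac12\big(f_1\ket0_v+f_0\ket1_v\big)\ket0_l+\tfrac12\big(f_2\ket0_v-f_0\ket2_v\big)\ket1_l .
\end{split}
\label{eq:Psi}
\end{equation}
Let $\theta=\arg f_0-\arg f_1$, with the convention $\arg0=0$. Let $P$ be the operator on $l$ with eigenvectors $\ket\pm=(e^{i\theta}\ket0\pm\ket1)/\sqrt2$ and eigenvalues
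\[
P_+=\frac{\cos(\pi/6)}{\cos(\pi/8)}\approx0.94,\qquad
P_-=\frac{\sin(\pi/6)}{\sin(\pi/8)}\approx1.31 .
\]
We define two Hermitian operators on mode $v$,
\begin{equation}
\begin{split}
H_1&=\Tr_l\big[\ket{\Psi_0}\bra{\Psi_0}-\ket{\Psi_1}\bra{\Psi_1}\big],\\
H_2&=\Tr_l\big[(P-s)\ket{\Psi_0}\bra{\Psi_0}+(P^{-1}-s)\ket{\Psi_1}\bra{\Psi_1}\big].
\end{split}
\label{eq:H}
\end{equation}
Output $v$ is measured with a detector tuned to the traceless part of $H_1+iH_2$. An outcome $\bra e$ leaves
\begin{equation}
\sum_xc_x\ket{1-x}_b\ket{\varphi_x}_l ,\qquad \ket{\varphi_x}=\braket e{\Psi_x} .
\label{eq:copy}
\end{equation}
The vectors $\ket{\varphi_x}$ are known from the record. As we will see, $H_1$ keeps their norms almost equal, and $H_2$ keeps their normalized overlap from rising appreciably above $s$.

\paragraph{Step 3: shaping the copy.}
Let $z=\braket{\varphi_0}{\varphi_1}$, $\mu=\min_x\braket{\varphi_x}{\varphi_x}$, and
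\begin{equation}
\lambda=\left[\mu-\frac{[\,|z|-s\mu\,]_+}{1-s}\right]_+ ,
\label{eq:lambda}
\end{equation}
where $[y]_+=\max(y,0)$. If $\lambda=0$, we declare failure. Otherwise we put $\sigma=z/\mu$ if $|z|\le s\mu$, and $\sigma=sz/|z|$ if not. In both cases $|\sigma|\le s$.

We next choose a unit vector $(g_1,\dots,g_n)$ such that the states
\[
\ket{\chi_x}=\sum_{k=1}^ng_k\ket{k-1+x},\qquad x=0,1,
\]
have overlap $\braket{\chi_0}{\chi_1}=\sum_{k=1}^{n-1}g_{k+1}^*g_k=\sigma$. Such a vector exists. The choice $g_k\propto\sin(\pi k/24)$ gives overlap $s$, since it satisfies $g_{k-1}+g_{k+1}=2sg_k$ with $g_0=g_{n+1}=0$. The choice $(1,0,\dots,0)$ gives zero. All intermediate moduli occur by continuity, and a phase linear in $k$ sets the argument.

We apply to the register $l$ the map $W$ defined by
\begin{equation}
W\ket{\varphi_x}=\sqrt\lambda\,\ket{\chi_x} .
\label{eq:W}
\end{equation}
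Its output is a new register $h'\in\mathbb Z_{2n}$ of $C$. The map is well defined and has norm at most one provided that the difference of the two Gram matrices,
\[
\begin{pmatrix}\braket{\varphi_0}{\varphi_0}-\lambda & z-\lambda\sigma\\ z^*-\lambda\sigma^* & \braket{\varphi_1}{\varphi_1}-\lambda\end{pmatrix},
\]
is positive semidefinite (cf.~\cite{Chefles04}). This holds because the diagonal entries are at least $\mu-\lambda\ge0$, and $|z-\lambda\sigma|=\mu-\lambda$ for both definitions of $\sigma$.

\paragraph{Step 4: loading the ring.}
We now teleport the register $h'$ onto the ring and $F$. This cannot fail, as both registers to be measured belong to the same photon. The method is due to Popescu \cite{Popescu95} (see also \cite{Boschi98,Yoran03}). Once steps 1--3 have been completed for all inputs, $C$ is detected, each pair $(h',h)$ being measured in the basis
\[
\frac1{\sqrt{2n}}\sum_he^{i\pi yh/n}\ket{h+t}\ket h,\qquad t,y\in\mathbb Z_{2n}.
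\]
Outcome $(t,y)$ maps $\ket\chi$ to $(2n)^{-1}\sum_he^{-i\pi yh/n}\braket{h+t}\chi\ket h_R\ket h_F$. Phase shifters on $F$ remove the phases, and a cyclic permutation of the modes of the ring and of $F$ removes the shift.

\paragraph{Step 5: absorbing the early bin.}
Mode $b$, taken as port 0, and the ring modes $1,\dots,n$ enter an $(n+1)$-port Fourier interferometer, as in \cite{KLM01}. It couples input $j$ to output $r$ with amplitude $\zeta^{jr}/\sqrt{n+1}$, where $\zeta=e^{2\pi i/(n+1)}$. We record the output photon numbers $k_0,\dots,k_n$ and their sum $k$. We then apply the phase $\zeta^{-\sum_rrk_r}$ to the value $h=k$ of $F$, and erase ring mode $n+k$ using $F$.

\paragraph{Step 6: readout.}
The values $h=k-1$ and $h=k$ of $F$ are taken as the qubit states $\ket0$ and $\ket1$. For two inputs, $F$ now occupies four known modes. One 50/50 beam splitter combines the modes $00$ and $11$, another combines $01$ and $10$, and the four outputs signal the four Bell states.

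\section{Results}\label{sec:results}

We first show that every run without a heralded failure is exact, and then bound the probability of failure.

\subsection{Error rates}

By Eqs.~(\ref{eq:copy}) and (\ref{eq:W}), the state after step 4 is
\begin{equation}
\sum_{k=1}^ng_k\sum_xc_x\,\ket{1-x}_b\,\ket{k-1+x}_R\,\ket{k-1+x}_F ,
\label{eq:loaded}
\end{equation}
up to a factor that does not depend on the input. For $0\le h\le n$, the occupied modes of $\ket h_R$ are $1,\dots,h$ and $n+h+1,\dots,2n$. In the term with index $k$, the occupied ports of the Fourier interferometer are therefore $0,\dots,k-1$ if $x=0$, and $1,\dots,k$ if $x=1$. Both patterns contain $k$ photons, so the measured sum selects one term of Eq.~(\ref{eq:loaded}). The sums $0$ and $n+1$, for which KLM teleportation fails, never occur.

The two patterns differ by a shift of one port. This shift multiplies the amplitude of each photon reaching output $r$ by $\zeta^r$. For every detection pattern, the amplitudes for $x=1$ and $x=0$ hence differ exactly by the phase $\zeta^{\sum_rrk_r}$, which step 5 removes.

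Of the remaining ring modes, $n+1,\dots,n+k-1$ are empty and $n+k+1,\dots,2n$ are occupied for both values of $x$, and they factor out. Mode $n+k$ contains $1-x$ photons. Since $x$ is also recorded in $F$, this mode can be erased, which leaves
\[
\sum_xc_x\ket{k-1+x}_F .
\]
Thus every successful record acts on the input as a scalar multiple of a known isometry into the modes of $F$. The same holds for $m$ inputs, whose joint state ends up in $2^m$ modes of one photon. There, an interferometer with additional ports and photon counters performs any desired measurement. In particular, the error rate of step 6 is zero for all four Bell states and for every value of $\xi$. The success probability does not depend on the input.

\subsection{Efficiency}

Failures occur only in the two erasures and in step 3. By Eq.~(\ref{eq:W}), steps 2 and 3 together succeed with probability $\sum_{f,e}\lambda$, which we now bound.

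Consider first the detector in mode $u$. Put $w=\frac13\sum_k|f_k|^2$ and $Y_f=\sum_k\omega^k|f_k|^2$. Equation (\ref{eq:det}) gives $\sum_f|Y_f|\le\xi$. Fourier inversion gives $|f_k|^2=w+\frac23\mathrm{Re}(\omega^{-k}Y_f)$, so that every product $|f_j||f_k|$ is within $\frac23|Y_f|$ of $w$. From Eq.~(\ref{eq:Psi}), the reduced states $\rho_x=\Tr_v\ket{\Psi_x}\bra{\Psi_x}$ are
\[
\rho_0=\frac14\begin{pmatrix}2|f_0|^2&\sqrt2f_0f_1^*\\ \sqrt2f_0^*f_1&|f_0|^2+|f_1|^2\end{pmatrix},\qquad
\rho_1=\frac14\begin{pmatrix}|f_0|^2+|f_1|^2&f_1f_2^*\\ f_1^*f_2&|f_0|^2+|f_2|^2\end{pmatrix}.
\]
Replacing all $|f_k|$ by $\sqrt w$ changes each entry by at most $|Y_f|/3$. With $\theta'=\arg f_1-\arg f_2$, it yields
\begin{equation}
\bar\rho_0=\frac w2\begin{pmatrix}1&e^{i\theta}/\sqrt2\\ e^{-i\theta}/\sqrt2&1\end{pmatrix},\qquad
\bar\rho_1=\frac w2\begin{pmatrix}1&e^{i\theta'}/2\\ e^{-i\theta'}/2&1\end{pmatrix},
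\label{eq:flat}
\end{equation}
and $\|\rho_x-\bar\rho_x\|_1\le2|Y_f|$.

Equation (\ref{eq:flat}) is the reason why the scheme works. The two traces are equal, so the outcome reveals nothing about $x$. The two Bloch vectors have lengths $1/\sqrt2$ and $1/2$, so the control photon holds some information about $x$, whatever the phases.

To quantify this, note that the diagonal entries of $\bar\rho_0$ in the basis $\ket\pm$ are $w\cos^2(\pi/8)$ and $w\sin^2(\pi/8)$. Those of $\bar\rho_1$ are $\frac w2[1\pm\frac12\cos(\theta-\theta')]$. As $P_+^{-1}>P_-^{-1}$, the quantity $\Tr(\bar\rho_1P^{-1})$ is largest for $\theta'=\theta$, where these entries are $w\cos^2(\pi/6)$ and $w\sin^2(\pi/6)$. Hence
\[
\Tr(\bar\rho_1P^{-1})\le\Tr(\bar\rho_0P)=w\Big(\cos\frac\pi6\cos\frac\pi8+\sin\frac\pi6\sin\frac\pi8\Big)=ws .
\]
(The choice of $P$ is suggested by Alberti's variational formula for the fidelity \cite{Alberti83}.) Returning to $\rho_x$ and using $\|P^{\pm1}-s\|\le1$, we find
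\begin{equation}
|\Tr H_1|\le4|Y_f|,\qquad \Tr H_2\le4|Y_f| .
\label{eq:traces}
\end{equation}

The detector in mode $v$ passes these two properties on to its individual outcomes. Let $N_f=\Tr\rho_0+\Tr\rho_1$, so that $\sum_fN_f=2$. We have $\|H_1\|,\|H_2\|\le N_f$, and the traceless part $X$ of $H_1+iH_2$ satisfies $\|X\|\le4N_f$. For each pair of outcomes $(f,e)$, define
\[
\begin{split}
\Delta&=\bra eH_1\ket e=\braket{\varphi_0}{\varphi_0}-\braket{\varphi_1}{\varphi_1},\\
\Gamma&=\bra eH_2\ket e=\bra{\varphi_0}(P-s)\ket{\varphi_0}+\bra{\varphi_1}(P^{-1}-s)\ket{\varphi_1}.
\end{split}
\]
Then $\Delta+i\Gamma=\bra eX\ket e+\frac13\braket ee\,\Tr(H_1+iH_2)$, and $\sum_e\braket ee=3$. Equations (\ref{eq:det}) and (\ref{eq:traces}) show that $\sum_e|\Delta|$ and $\sum_e[\Gamma]_+$ are each at most $4\xi N_f+4|Y_f|$. Summing over $f$ gives
\begin{equation}
\sum_{f,e}|\Delta|\le12\xi,\qquad \sum_{f,e}[\Gamma]_+\le12\xi .
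\label{eq:sums}
\end{equation}

The squared norms of the two vectors $\ket{\varphi_x}$ add up to $2\mu+|\Delta|$, and the sum of this quantity over all outcomes is 2. Hence $\sum_{f,e}\mu\ge1-6\xi$. Furthermore, the Cauchy--Schwarz inequality for $P^{1/2}\ket{\varphi_0}$ and $P^{-1/2}\ket{\varphi_1}$ gives
\[
2|z|\le\bra{\varphi_0}P\ket{\varphi_0}+\bra{\varphi_1}P^{-1}\ket{\varphi_1}=\Gamma+s(2\mu+|\Delta|),
\]
so that $[\,|z|-s\mu\,]_+\le\frac12([\Gamma]_++|\Delta|)$. From Eqs.~(\ref{eq:lambda}) and (\ref{eq:sums}), and since $1-s>0.0085$, we obtain
\begin{equation}
\sum_{f,e}\lambda\ge1-6\xi-\frac{12\xi}{1-s}\ge1-1420\,\xi .
\end{equation}
By Eq.~(\ref{eq:erase}), the two erasures add at most $\xi$ to the failure probability of each input. All $m$ inputs are therefore transferred with probability at least $1-1500m\xi$. Choosing $\xi=\epsilon/(1500m)$ proves the result stated in the introduction, and Eq.~(\ref{eq:main}) is the case $m=2$.

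The BSM uses eight tuned detectors, and these are the only parts of the analyzer that grow as $\epsilon$ decreases. Table \ref{tab:results} compares its nonclassical resources with those of earlier error-free analyzers.

\begin{table}[h]
\caption{Number of nonclassical auxiliary photons with which different error-free analyzers reach a given efficiency, assuming ideal components. Laser light is not counted. A dash means that the analyzer does not reach this efficiency.}
\begin{center}
\begin{tabular}{|l||c|c|c|c|c|}
\hline
Analyzer & 50\% & 75\% & 99\% & 99.9\% & $1-10^{-6}$\\
\hline
Beam splitter \cite{Valivarthi14} & 0 & -- & -- & -- & --\\
Unentangled photons \cite{Ewert14,Yamazaki23} & 0 & 4 & -- & -- & --\\
Entangled photons \cite{Grice11} & 0 & 2 & 126 & 1022 & 1\,048\,574\\
This work & 50 & 50 & 50 & 50 & 50\\
\hline
\end{tabular}
\end{center}
\label{tab:results}
\end{table}

We add two remarks. First, the state in Eq.~(\ref{eq:aux}) can be heralded from single photons before the qubits arrive. Ring modes $j$ and $j+n$ always share exactly one photon, so each term assigns one mode to every photon within its own group of modes. One spreads $C$ uniformly over its modes and moves the other photons by swaps that are controlled by the modes of $C$. Each controlled swap is a Mach--Zehnder interferometer containing the heralded conditional sign gate of \cite{KLM01}. The mean number of single photons consumed is very large, but it does not depend on $\epsilon$.

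Second, the analyzer is sensitive to loss. If all detectors have efficiency $\eta_{det}$, this uniform loss commutes with every passive interferometer and can be moved to the inputs. For the laser it is compensated by a larger amplitude. The other 52 photons all survive with probability $\eta_{det}^{52}$, and the correct Bell state is thus returned with probability at least $(1-\epsilon)\eta_{det}^{52}$. This bound exceeds Eq.~(\ref{eq:standard}) only if $\eta_{det}>2^{-1/50}\approx98.6\%$, and runs with lost photons may give wrong results. We therefore claim no gain for the detectors used in \cite{Valivarthi14}.

\section{Conclusions and Outlook}\label{sec:conclusions}

We have shown that an error-free, linear-optical BSM can be made arbitrarily efficient with one fixed state of 50 auxiliary photons, if laser light and feed-forward are available. The proof applies to any encoding of a qubit in one photon and two modes. Adding a Bell pair yields exact teleportation with 52 auxiliary photons. Gate teleportation \cite{Gottesman99}, which uses two BSMs and a four-photon state, yields an exact controlled-NOT gate with 104. In both cases the failure probability is arbitrarily small. Our bound leaves a small failure probability for every finite circuit, so there is no conflict with \cite{Lutkenhaus99}.

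The construction establishes what is possible in principle, and is far from being practical. The control photon occupies $(4n)^2=8464$ modes, and our bound on the number of feed-forward steps is very large. We have not tried to optimize either, and we do not claim that 50 is the smallest possible photon number. A partial copy with overlap at most $\cos(\pi/(n+1))$ requires a ring of only $n$ photons, so a stronger copy in step 2 would directly shrink the auxiliary state. It remains open how few nonclassical photons suffice, and whether the scheme can be protected against loss.

\begin{thebibliography}{99}

\bibitem{Calsamiglia01} J. Calsamiglia and N. L\"utkenhaus, ``Maximum efficiency of a linear-optical Bell-state analyzer,'' Appl. Phys. B \textbf{72}, 67 (2001).

\bibitem{Valivarthi14} R. Valivarthi \textit{et al.}, ``Efficient Bell state analyzer for time-bin qubits with fast-recovery WSi superconducting single photon detectors,'' Opt. Express \textbf{22}, 24497 (2014); arXiv:1410.4861.

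\bibitem{Bianchi25} L. Bianchi, C. Marconi and D. Bacco, ``Bell state measurements in quantum optics: a review of recent progress and open challenges,'' arXiv:2509.18756.

\bibitem{Ewert14} F. Ewert and P. van Loock, ``3/4-efficient Bell measurement with passive linear optics and unentangled ancillae,'' Phys. Rev. Lett. \textbf{113}, 140403 (2014).

\bibitem{Yamazaki23} T. Yamazaki, R. Ikuta and T. Yamamoto, ``Stabilizer formalism in linear optics and application to Bell-state discrimination,'' arXiv:2301.06551.

\bibitem{Zaidi13} H. A. Zaidi and P. van Loock, ``Beating the one-half limit of ancilla-free linear optics Bell measurements,'' Phys. Rev. Lett. \textbf{110}, 260501 (2013).

\bibitem{Kilmer19} T. Kilmer and S. Guha, ``Boosting linear-optical Bell measurement success probability with predetection squeezing and imperfect photon-number-resolving detectors,'' Phys. Rev. A \textbf{99}, 032302 (2019).

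\bibitem{Bayerbach23} M. J. Bayerbach, S. E. D'Aurelio, P. van Loock and S. Barz, ``Bell-state measurement exceeding 50\% success probability with linear optics,'' Sci. Adv. \textbf{9}, eadf4080 (2023).

\bibitem{Hauser24} N. Hauser \textit{et al.}, ``Boosted Bell-state measurements for photonic quantum computation,'' arXiv:2410.16380.

\bibitem{Bayerbach26} M. J. Bayerbach, S. E. D'Aurelio and S. Barz, ``Boosted entanglement swapping,'' arXiv:2611.05497.

\bibitem{Kwiat98} P. G. Kwiat and H. Weinfurter, ``Embedded Bell-state analysis,'' Phys. Rev. A \textbf{58}, R2623 (1998).

\bibitem{Reiss26} S. D. Rei{\ss} and P. van Loock, ``Optimal logical Bell measurements on stabilizer codes with linear optics,'' arXiv:2601.08820.

\bibitem{Grice11} W. P. Grice, ``Arbitrarily complete Bell-state measurement using only linear optical elements,'' Phys. Rev. A \textbf{84}, 042331 (2011).

\bibitem{KLM01} E. Knill, R. Laflamme and G. J. Milburn, ``A scheme for efficient quantum computation with linear optics,'' Nature \textbf{409}, 46 (2001).

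\bibitem{Franson02} J. D. Franson, M. M. Donegan, M. J. Fitch, B. C. Jacobs and T. B. Pittman, ``High-fidelity quantum logic operations using linear optical elements,'' Phys. Rev. Lett. \textbf{89}, 137901 (2002).

\bibitem{Lutkenhaus99} N. L\"utkenhaus, J. Calsamiglia and K.-A. Suominen, ``Bell measurements for teleportation,'' Phys. Rev. A \textbf{59}, 3295 (1999).

\bibitem{Takeoka06} M. Takeoka, M. Sasaki and N. L\"utkenhaus, ``Binary projective measurement via linear optics and photon counting,'' Phys. Rev. Lett. \textbf{97}, 040502 (2006).

\bibitem{Walgate00} J. Walgate, A. J. Short, L. Hardy and V. Vedral, ``Local distinguishability of multipartite orthogonal quantum states,'' Phys. Rev. Lett. \textbf{85}, 4972 (2000).

\bibitem{Dolinar73} S. J. Dolinar, ``An optimum receiver for the binary coherent state quantum channel,'' MIT Research Laboratory of Electronics, Quarterly Progress Report \textbf{111}, 115 (1973).

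\bibitem{Ralph05} T. C. Ralph, A. P. Lund and H. M. Wiseman, ``Adaptive phase measurements in linear optical quantum computation,'' J. Opt. B \textbf{7}, S245 (2005).

\bibitem{Reck94} M. Reck, A. Zeilinger, H. J. Bernstein and P. Bertani, ``Experimental realization of any discrete unitary operator,'' Phys. Rev. Lett. \textbf{73}, 58 (1994).

\bibitem{Chefles04} A. Chefles, R. Jozsa and A. Winter, ``On the existence of physical transformations between sets of quantum states,'' Int. J. Quantum Inf. \textbf{2}, 11 (2004).

\bibitem{Popescu95} S. Popescu, ``An optical method for teleportation,'' arXiv:quant-ph/9501020.

\bibitem{Boschi98} D. Boschi, S. Branca, F. De Martini, L. Hardy and S. Popescu, ``Experimental realization of teleporting an unknown pure quantum state via dual classical and Einstein-Podolsky-Rosen channels,'' Phys. Rev. Lett. \textbf{80}, 1121 (1998).

\bibitem{Yoran03} N. Yoran and B. Reznik, ``Deterministic linear optics quantum computation with single photon qubits,'' Phys. Rev. Lett. \textbf{91}, 037903 (2003).

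\bibitem{Alberti83} P. M. Alberti, ``A note on the transition probability over C*-algebras,'' Lett. Math. Phys. \textbf{7}, 25 (1983).

\bibitem{Gottesman99} D. Gottesman and I. L. Chuang, ``Demonstrating the viability of universal quantum computation using teleportation and single-qubit operations,'' Nature \textbf{402}, 390 (1999).

\end{thebibliography}
\end{document}
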